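\documentclass[11pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf R}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\Cb}{\mathcal C_b}
\newcommand{\PP}{\mathcal P}
\newcommand{\X}{\mathbf X}
\newcommand{\XX}{\mathbb X}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}
\title{A normal form for rough stochastic differential equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

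\begin{abstract}
We conjugate rough stochastic differential equations to It\^o equations without loss of regularity. The well-posedness theorem of Friz, Hocquet and L\^e is extended to rough paths of every H\"older exponent. Under elliptic noise it is shown to hold with one derivative less on the rough vector field and with a bounded measurable drift.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

An It\^o equation $dY_t=b_t(Y_t)dt+\sigma_t(Y_t)dB_t$ is well posed for Lipschitz coefficients, and under much weaker conditions when the noise is elliptic \cite{Zvo,Ver,SV}. A rough differential equation $dY_t=f(Y_t)d\X_t$, with $\X$ an $\alpha$-H\"older rough path and $f\in\Cb^\gamma$, has solutions when $\gamma>1/\alpha-1$, and they are unique when $\gamma\ge1/\alpha$ \cite{Lyo,Dav}. Davie's examples show that neither threshold can be lowered in general.

Friz, Hocquet and L\^e \cite{FHL} developed a theory of \emph{rough stochastic differential equations} (RSDEs)
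\begin{equation}\label{rsde}
dY_t=b_t(Y_t)dt+\sigma_t(Y_t)dB_t+f(Y_t)d\X_t,\qquad Y_0=\xi .
\end{equation}
These describe a diffusion conditioned on an observation or on a common noise. Their main theorem gives existence, uniqueness, exponential moments and local Lipschitz dependence on the data. It assumes that $\alpha>1/3$, that $\gamma>1/\alpha$, and that $b,\sigma$ are progressive, bounded and Lipschitz.

\medskip
\emph{Two questions.} Is the restriction $\alpha>1/3$ needed? And does an elliptic $\sigma$ compensate for a lack of regularity, even though $\X$ is deterministic and dominates $B$ at small scales? Well-posedness in the manner of Stroock and Varadhan is listed as an open question in the introduction of \cite{FHL}. Our answers can be summarized as follows.

\begin{theorem}\label{thm.main}
Let $\alpha\in(0,\frac12]$, let $\X$ be an $\alpha$-H\"older rough path, geometric or branched, and let $f\in\Cb^\gamma$.
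\begin{enumerate}
\item[(i)] Let $\gamma\ge1/\alpha$. If $b,\sigma$ are progressive and locally Lipschitz, with $|b|+|\sigma|^2\lesssim1+|y|$, then \eqref{rsde} has a unique solution. If $\gamma>1/\alpha$ and $b,\sigma$ are bounded and Lipschitz, the solution is locally Lipschitz in $(\xi,b,\sigma,f,\X)$, and $f$ may also be random and time dependent.
\item[(ii)] Let $\gamma>1/\alpha-1$. Let $b,\sigma$ be deterministic, bounded and measurable, with $\sigma\sigma^\dagger$ uniformly elliptic. If $\sigma$ is Lipschitz in space, then \eqref{rsde} has a pathwise unique strong solution. If $\sigma\sigma^\dagger$ is only continuous in space, uniformly in time, then it has a weak solution, unique in law.
\item[(iii)] For bounded $b,\sigma$ and deterministic $f$, these solutions have Gaussian tails.
\end{enumerate}
\end{theorem}

The precise statements are Theorems \ref{thm.lip}, \ref{thm.stab} and \ref{thm.random} for (i), Theorems \ref{thm.ell} and \ref{thm.weak} for (ii), and Corollary \ref{cor.tail} for (iii). Theorem \ref{thm.random} contains the existence and uniqueness theorem \cite[Thm.~4.6]{FHL}. For a driver of Brownian regularity, (ii) asks for $f\in\Cb^{1+}$ and a measurable $b$, where \cite{FHL} asks for $f\in\Cb^{2+}$ and a Lipschitz $b$.

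The main tool is a \emph{normal form} (Theorem \ref{thm.nf}). The flow of $f\,d\X$ is less regular than $f$, and it need not exist when $\gamma<1/\alpha$. We therefore remove the rough term only up to an ordinary drift. We construct deterministic diffeomorphisms $u_t$ and a bounded vector field $v_t$ such that $Y$ solves \eqref{rsde} if and only if
\begin{equation}\label{conj}
d\,u_t(Y_t)=\big(v_t+Du_t\,b_t+\tfrac12D^2u_t:\sigma_t\sigma_t^\dagger\big)(Y_t)\,dt+(Du_t\,\sigma_t)(Y_t)\,dB_t .
\end{equation}
Both $v$ and $D^2u$ are H\"older in space if $\gamma>1/\alpha-1$, log-Lipschitz if $\gamma=1/\alpha$, and Lipschitz if $\gamma>1/\alpha$. Davie's two thresholds thus become those of Peano and Osgood, and the classical theory of It\^o equations applies.

\medskip
\emph{Earlier work.} The theory of \cite{FHL} was extended to jumps in \cite{AP} and connected with rough semimartingales in \cite{DFP}. Huber \cite{Hub} proves weak existence for coefficients of linear growth and a Yamada--Watanabe theorem, and announces pathwise uniqueness on an affine class. These works concern rough paths of level two. At $\gamma=1/\alpha$, uniqueness for $\frac13<\alpha<\frac12$ is \cite[Thm.~4.10]{FHL}, while existence is obtained there for deterministic coefficients. Transformation by the exact flow \cite{CDFO} is the ancestor of our method, but it costs additional derivatives of $f$. The joint lift of $(B,\X)$ in \cite{DOR} costs derivatives of $\sigma$.

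The result closest to (ii) is that of Matsuda and Mayorcas \cite{MM}. They reach the exponent $1/H-1$ for $dY=f(Y)dB^H$, with $f$ elliptic and $B^H$ a fractional Brownian motion, $H\in(\frac13,\frac12)$. There, as in the works on irregular drifts \cite{CD,DG,HL}, the regularization comes from the randomness of the rough driver. Here the driver is an arbitrary fixed rough path and $f$ may be degenerate.

We borrow several ideas. Defining solutions by Euler steps is due to Davie \cite{Dav}, and taking an approximate flow as the basic object is due to Bailleul \cite{Bai}. Our dyadic construction shares a defect between the two halves of an interval, as in the extension theorem of Lyons and Victoir \cite{LV}. Its use follows Zvonkin \cite{Zvo}.

\medskip
\noindent\textbf{Scope and outlook.} Sections \ref{sec.prep}--\ref{sec.rsde} treat deterministic, possibly time-dependent $f$. Random $f$ is treated in Appendix \ref{app}, for $\gamma>1/\alpha$ only; part (ii) is false for random $f$ (Remark \ref{rem.sharp}). We measure stability in uniform norms and do not pursue the controlled-path norms of \cite[Thm.~4.9]{FHL}. Below $\gamma=1/\alpha$ we prove H\"older dependence on $\X$ and leave Lipschitz dependence open.

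\medskip
\noindent\textbf{Notation.} After rescaling, time runs over $[0,1]$. The processes $Y,B,X$ take values in $\R^d,\R^{d_B},\R^{d_X}$. For times $s\le r\le t$ we write $h=t-s$, $\delta Y_{s,t}=Y_t-Y_s$ and $\delta J_{s,r,t}=J_{s,t}-J_{s,r}-J_{r,t}$. The dyadic partition of mesh $h_n=2^{-n}$ is $\PP_n$, and $D_n$ is its set of endpoints. Throughout,
\[
N=\lfloor1/\alpha\rfloor,\qquad 1/\alpha-1<\gamma\le N+1,
\]
where the upper bound is no loss of generality. Constants in $\lesssim$ depend only on the exponents, the dimensions and the bounds in the hypotheses. The letter $\theta$ denotes a positive exponent which may decrease from line to line.

\section{Preparations}\label{sec.prep}

\subsection{Framework}
\subsubsection{Function spaces}
Let $|g|_0$ be the supremum norm. For $\beta=j+\nu$ with $j\ge0$ an integer and $\nu\in(0,1]$, the norm $|g|_\beta$ of $\Cb^\beta$ is $\sum_{i\le j}|D^ig|_0$ plus the $\nu$-H\"older constant of $D^jg$. Thus $\Cb^1$ consists of the bounded Lipschitz functions. The identity
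\begin{equation}\label{ftc}
g\circ\phi-g\circ\psi=\Big(\int_0^1Dg\big(\psi+\lambda(\phi-\psi)\big)d\lambda\Big)(\phi-\psi)
\end{equation}
has two consequences. If $j\in\{0,1,2\}$ and $|\phi-\id|_j+|\psi-\id|_j\lesssim1$, then
\begin{equation}\label{comp1}
|g\circ\phi-g\circ\psi|_j\lesssim|Dg|_j\,|\phi-\psi|_j .
\end{equation}
If $|Dg|_1+|D\bar g|_1\lesssim1$, then
\begin{multline}\label{comp2}
|(g\circ\phi-g\circ\psi)-(\bar g\circ\bar\phi-\bar g\circ\bar\psi)|_0
\lesssim|(\phi-\psi)-(\bar\phi-\bar\psi)|_0\\
+|\phi-\psi|_0\big(|Dg-D\bar g|_0+|\phi-\bar\phi|_0+|\psi-\bar\psi|_0\big).
\end{multline}

\subsubsection{Rough paths}
Let $\tau$ range over the rooted trees with $|\tau|\le N$ vertices, decorated by $1,\dots,d_X$. A branched $\alpha$-H\"older rough path \cite{Gub} is a family of real numbers with $|X^\tau_{s,t}|\lesssim h^{\alpha|\tau|}$ that satisfies Chen's relation
\[
X^\tau_{s,t}=\sum_{\tau'}X^{\tau\setminus\tau'}_{s,r}X^{\tau'}_{r,t}.
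\]
Here $\tau'$ is empty or a subtree containing the root, and $X$ is extended multiplicatively to forests. We set $\rho_\alpha(\X,\bar\X)=\sup h^{-\alpha|\tau|}|X^\tau_{s,t}-\bar X^\tau_{s,t}|$. For $N=2$ these are the rough paths $(X,\XX)$ of \cite{FHL}. Every weakly geometric rough path defines a branched one \cite{HK}.

If $\tau$ has root $i$ and branches $\tau_1,\dots,\tau_j$, put $f_\tau=D^jf_i(f_{\tau_1},\dots,f_{\tau_j})$. The Euler step is
\begin{equation}\label{euler}
\Phi_{s,t}=\id+\sum_{k=1}^NG^k_{s,t},\qquad G^k_{s,t}=\sum_{|\tau|=k}\frac{X^\tau_{s,t}}{|\mathrm{Aut}\,\tau|}\,f_\tau .
\end{equation}
For $N=2$ this is $\id+f\,\delta X_{s,t}+(Df)f\,\XX_{s,t}$.

\subsubsection{Stochastic setup}\label{sec.neg}
We work on a complete stochastic basis carrying an $\{\F_t\}$-Brownian motion $B$, and write $\E_s=\E(\cdot|\F_s)$. For a random variable $A$ attached to an interval $[s,t]$ we use the mixed norms of \cite{FHL},
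\[
\|A|\F_s\|_m=(\E_s|A|^m)^{1/m},\qquad\|A\|_{m,q}=\big\|\|A|\F_s\|_m\big\|_q .
\]

Let $\pi_n$ be deterministic partitions with mesh tending to zero. An array $(A_{s,t})_{[s,t]\in\pi_n,\,n\ge1}$ is \emph{negligible} if $A=A'+A''$, where $A''_{s,t}\in L_2(\F_t)$, $\E_sA''_{s,t}=0$, and
\[
\sum_{\pi_n}|A'_{s,t}|\to0\ \text{ in probability},\qquad\sum_{\pi_n}\E|A''_{s,t}|^2\to0 .
\]
Negligible arrays form a vector space, stable under multiplication by uniformly bounded $\F_s$-measurable factors. They satisfy $\sum_{\pi_n}|A|^2\to0$ in probability. By Doob's inequality, their partial sums tend to zero uniformly in probability.

If $H^n$ is progressive and $\int_0^1|H^n|^2dr\to0$ in probability, then $\int_s^tH^ndB$ is negligible. Indeed, choose $c_n\to0$ with $\mathbb P(\int_0^1|H^n|^2dr\ge c_n)\to0$, and define $A''$ by stopping when $\int_0^\cdot|H^n|^2dr$ reaches $c_n$.

\subsection{Euler families}
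The pair $(f,\X)$ will enter only through the steps $\Phi$ and their defect
\[
\partial\Phi_{s,r,t}=\Phi_{r,t}\circ\Phi_{s,r}-\Phi_{s,t}.
\]

\begin{definition}
Maps $\Phi_{s,t}=\id+\sum_{k\le N}G^k_{s,t}$ of $\R^d$ form an \emph{Euler family} if, for some $\eps>0$,
\[
|G^k_{s,t}|_{\gamma+1-k}\lesssim h^{k\alpha},\qquad|\partial\Phi_{s,r,t}|_0\lesssim h^{1+\eps}.
\]
The family is \emph{of type} $\eta\ge0$ if also $\alpha\gamma\ge1+\eta$ and $|\partial\Phi_{s,r,t}|_1\lesssim h^{1+\eta}$. By convention every Euler family is of type $-1$.

Put $\varrho_{-1}(\Phi,\bar\Phi)=\sup_{s,t}|\Phi_{s,t}-\bar\Phi_{s,t}|_0$. For $\eta>0$, let $\varrho_\eta(\Phi,\bar\Phi)$ be the least $\varrho$ such that
\[
|G^k_{s,t}-\bar G^k_{s,t}|_{\gamma-k}\le\varrho h^{k\alpha},\qquad|\partial\Phi_{s,r,t}-\partial\bar\Phi_{s,r,t}|_0\le\varrho h^{1+\eta}.
\]
\end{definition}

\begin{proposition}\label{prop.euler}
For $f\in\Cb^\gamma$, formula \eqref{euler} defines an Euler family. It is of type $\eta=\alpha\gamma-1$ if $\gamma\ge1/\alpha$. On bounded sets of data,
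\[
\varrho_{-1}\lesssim|f-\bar f|_{N-1}+\sup_{\tau,s,t}|X^\tau_{s,t}-\bar X^\tau_{s,t}|,
\]
and $\varrho_\eta\lesssim|f-\bar f|_{\gamma-1}+\rho_\alpha(\X,\bar\X)$ if $\gamma>1/\alpha$.
\end{proposition}

\begin{proof}
The field $f_\tau$ is multilinear in derivatives of $f$ of order less than $|\tau|$. This gives the bounds on $G^k$ and $G^k-\bar G^k$. To treat the defect, fix $x$, let $\ell=h^\alpha$, and put
\[
c_k=\ell^{-k}G^k_{r,t},\qquad p(\lambda)=x+\sum_k(\lambda/\ell)^kG^k_{s,r}(x),\qquad g_k=c_k\circ p\ \text{ on }[0,1].
\]
Then $|c_k|_{\gamma+1-k}+|g_k|_{\gamma+1-k}\lesssim1$ and
\[
\Phi_{r,t}\circ\Phi_{s,r}(x)=p(\ell)+\sum_k\ell^kg_k(\ell).
\]
The composition law for Butcher series \cite{HW,Gub} and Chen's relation say the following: the right-hand side becomes $\Phi_{s,t}(x)$ when each $g_k$ is replaced by its Taylor polynomial of degree $N-k$ at $0$. This is an algebraic identity in the derivatives of $f$ at $x$ of order at most $N-1<\gamma$. Writing $\mathcal R_j$ for the remainder after degree $j$, we get
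\begin{equation}\label{rem}
\partial\Phi_{s,r,t}(x)=\sum_k\ell^k\,\mathcal R_{N-k}g_k(\ell),\qquad|\mathcal R_jg(\ell)|\lesssim\ell^{j+\nu}|g|_{j+\nu}\quad(0\le\nu\le1).
\end{equation}
Taking $\nu=(\gamma+1-N)\wedge1$ gives $|\partial\Phi|_0\lesssim h^{\alpha((\gamma\wedge N)+1)}$, and this exponent exceeds $1$.

Now let $\gamma\ge1/\alpha\ge N$, so that all $G^k$ are Lipschitz. Form $\bar g_k$ from $(\bar x,\bar f,\bar\X)$. By \eqref{ftc}, or by the Lipschitz bound on $c_k$ when $\gamma=k$,
\[
|g_k-\bar g_k|_{\gamma-k}\lesssim|x-\bar x|+|f-\bar f|_{\gamma-1}+\rho_\alpha(\X,\bar\X).
\]
By \eqref{rem} with $\nu=\gamma-N$, the difference $\partial\Phi(x)-\partial\bar\Phi(\bar x)$ is at most $Ch^{\alpha\gamma}$ times this right-hand side. The remaining claims follow.
\end{proof}

\begin{example}[Controlled time dependence]\label{ex.cvf}
Let $N=2$ and $\sup_t(|f_t|_\gamma+|f'_t|_{\gamma-1})<\infty$. Put $F=(Df)f+f'$, $R^f_{s,t}=\delta f_{s,t}-f'_s\delta X_{s,t}$ and $\Phi_{s,t}=\id+f_s\delta X_{s,t}+F_s\XX_{s,t}$. Chen's relation gives
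\begin{equation}\label{cvf}
\partial\Phi_{s,r,t}=\Theta+\big(R^f_{s,r}\,\delta X_{r,t}+\delta F_{s,r}\,\XX_{r,t}\big)\circ\Phi_{s,r}.
\end{equation}
Here $\Theta$ is the sum in \eqref{rem} for $\ell c_1=f_s\delta X_{r,t}$ and $\ell^2c_2=F_s\XX_{r,t}+f'_s(\delta X_{s,r}\otimes\delta X_{r,t})$, so it obeys the bounds just proved. Consider the conditions
\[
|R^f_{s,t}|_j\lesssim h^{\alpha+\beta_j},\qquad|\delta F_{s,t}|_j\lesssim h^{\beta_j}.
\]
If they hold for $j=0$ with $2\alpha+\beta_0>1$, then $\Phi$ is an Euler family. If they also hold for $j=1$ and $\eta=\min\{\alpha\gamma,2\alpha+\beta_1\}-1\ge0$, then it is of type $\eta$. This covers the deterministic vector fields in \cite[Thms.~4.6 and 4.10]{FHL}.
\end{example}

\subsection{Smoothing the steps}
Decreasing the exponents if necessary, we assume from now on that
\[
\eta\le\eps\le\min\{\alpha,\alpha(\gamma+1)-1\}.
\]
Fix $\chi\in C_c^\infty(\R^d)$ with integral $1$ and vanishing moments of orders $1,\dots,N$, and let $\chi_\ell=\ell^{-d}\chi(\cdot/\ell)$. We mollify each step at the scale of its own displacement:
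\[
\mu_{s,t}=\id+(\Phi_{s,t}-\id)*\chi_\ell,\qquad\ell=(t-s)^\alpha,\qquad\mu_{s,s}=\id .
\]

\begin{lemma}\label{lem.smooth}
If $\Phi$ is of type $\eta$, then
\begin{gather*}
|\mu_{s,t}-\id|_1\lesssim h^\alpha,\qquad|\mu_{s,t}-\id|_2\lesssim h^\eps,\qquad|\mu_{s,t}-\id|_3\lesssim h^\eta,\\
|\mu_{s,t}-\Phi_{s,t}|_0+|\partial\mu_{s,r,t}|_0\lesssim h^{1+\eps},\qquad|\partial\mu_{s,r,t}|_1\lesssim h^{1+\eta}.
\end{gather*}
For two families of type $\eta\ne0$,
\[
|\mu_{s,t}-\bar\mu_{s,t}|_2\lesssim\varrho_\eta h^\eta,\qquad|\partial\mu_{s,r,t}-\partial\bar\mu_{s,r,t}|_0\lesssim\varrho_\eta h^{1+\eta}.
\]
\end{lemma}

\begin{proof}
For $0\le\beta\le N+1$ and integers $j\ge0$ we have the standard estimates
\[
|g*\chi_\ell|_j\lesssim\ell^{-(j-\beta)^+}|g|_\beta,\qquad|g*\chi_\ell-g|_j\lesssim\ell^{\beta-j}|g|_\beta\ \text{ if }j\le\beta .
\]
The first gives $|\mu-\id|_j\lesssim\ell^{1\wedge(\gamma+1-j)}$. Since $2\alpha\le1$, we have $\gamma>1$, $\alpha(\gamma-1)\ge\eps$ and $\alpha(\gamma-2)\ge\eta$. This proves the first line.

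Put $q=\mu-\Phi$. The second estimate gives $|q|_0\lesssim\ell^{\gamma+1}\le h^{1+\eps}$, and $|q|_1\lesssim\ell^\gamma\le h^{1+\eta}$ if $\eta\ge0$. Moreover
\begin{equation}\label{dmu}
\partial\mu-\partial\Phi=(\mu_{r,t}\circ\mu_{s,r}-\mu_{r,t}\circ\Phi_{s,r})+q_{r,t}\circ\Phi_{s,r}-q_{s,t}.
\end{equation}
So \eqref{comp1} gives the second line. (For $\eta=-1$, the bound $|\partial\mu|_1\lesssim1$ follows from the first line.)

If $\eta>0$, the same estimates give $|\mu-\bar\mu|_2\lesssim\varrho_\eta\ell^{1\wedge(\gamma-2)}$ and $|q-\bar q|_0\lesssim\varrho_\eta\ell^\gamma$. Subtract the two versions of \eqref{dmu}, using \eqref{comp2} for the bracket and the Lipschitz bound on $q$ for the next term. If $\eta=-1$, use $|\mu-\bar\mu|_j\lesssim\varrho_{-1}\ell^{-j}$ for $j=0,2$, together with $\ell^{-2}\le h^{-1}$.
\end{proof}

\section{Normal form and stochastic calculus}

\subsection{The change of variables}
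For a family of type $\eta$ define concave moduli
\[
\varpi_n(x)=\min\{h_n^\eps,\,xh_n^\eta\},\qquad\varpi=\sum_{n\ge0}\varpi_n .
\]
With $\kappa=\eps/(1+\eps)$ we have
\begin{equation}\label{mod}
\varpi(x)\lesssim x^\kappa\ \text{ always},\qquad\varpi(x)\lesssim x\log(e+1/x)\ \text{ if }\eta\ge0,\qquad\varpi(x)\lesssim x\ \text{ if }\eta>0 .
\end{equation}

\begin{theorem}[Normal form]\label{thm.nf}
Let $\Phi$ be an Euler family of type $\eta$. There are $C^2$ diffeomorphisms $u_t$ of $\R^d$ and a bounded Borel map $v\colon[0,1]\times\R^d\to\R^d$ with the following properties.
\begin{enumerate}
\item[(a)] $u_0=\id$, $|u_t-\id|_2\le\frac12$ and $|u_t-u_s|_2\lesssim h^\theta$.
\item[(b)] $D^2u_t$ and $v_t$ have modulus of continuity $C\varpi$, uniformly in $t$.
\item[(c)] $|u_t\circ\Phi_{s,t}-u_s-\int_s^tv_r\,dr|_0\lesssim h^{1+\theta}$.
\item[(d)] For two families with the same bounds, $\sup_t(|u_t-\bar u_t|_2+|v_t-\bar v_t|_0)$ is at most $C\varrho_{-1}^\theta$, and at most $C\varrho_\eta$ if $\eta>0$.
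\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: construction.} Let $n_0$ be large and $n\ge n_0$. By Lemma \ref{lem.smooth}, the step $\mu$ over an interval of $\PP_{n+1}$ is a smooth diffeomorphism. Both $\phi=\mu$ and $\phi=\mu^{-1}$ satisfy
\begin{equation}\label{phi}
|\phi-\id|_2\lesssim h_n^\eps,\qquad|\phi-\id|_3\lesssim h_n^\eta,\qquad|g\circ\phi|_2\le(1+Ch_n^\eps)|g|_2,
\end{equation}
with constants independent of $n_0$.

Set $u_t=\id$ for $t\in D_{n_0}$. If $u$ is defined on $D_n$ and $r$ is the midpoint of $I=[s,t]\in\PP_n$, set
\begin{equation}\label{mid}
u_r=\tfrac12\big(u_t\circ\mu_{r,t}+u_s\circ\mu_{s,r}^{-1}\big).
\end{equation}
Define also
\[
v_I=\frac{u_t\circ\mu_{s,t}-u_s}{h_n},\qquad e_I=\frac{u_t\circ\mu_{r,t}\circ\mu_{s,r}-u_t\circ\mu_{s,t}}{h_n}.
\]
Substituting \eqref{mid} gives
\begin{equation}\label{vrec}
v_{[s,r]}=v_I+e_I,\qquad v_{[r,t]}=(v_I+e_I)\circ\mu_{s,r}^{-1}.
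\end{equation}

\emph{Step 2: bounds in space.} Let $a_n=\max_{D_n}|u_t-\id|_2$. Since $u\circ\phi-\id=(u-\id)\circ\phi+(\phi-\id)$ and \eqref{mid} is a convex combination, \eqref{phi} gives
\[
1+a_{n+1}\le(1+Ch_n^\eps)(1+a_n),\qquad a_{n_0}=0 .
\]
We fix $n_0$ so large that $a_n\le\frac12$ for all $n$. By \eqref{comp1} and Lemma \ref{lem.smooth},
\begin{equation}\label{eI}
|e_I|_0\lesssim h_n^\eps,\qquad|e_I|_1\lesssim h_n^\eta .
\end{equation}
In particular the $v_I$ are uniformly bounded, by \eqref{vrec}.

Suppose that $w_n$ is a concave modulus of continuity for all $D^2u_t$, $t\in D_n$, and all $v_I$, $I\in\PP_n$. We can start with $w_{n_0}=C\varpi_0$. By concavity, composition with $\phi$ multiplies such a modulus by at most $1+Ch_n^\eps$. Consider the formula
\[
D^2(u\circ\phi)=(D^2u\circ\phi)(D\phi,D\phi)+(Du\circ\phi)D^2\phi .
\]
By \eqref{phi} we have $|D\phi|_0\le1+Ch_n^\eps$, and both $D\phi$ and the last summand have modulus $C\varpi_n$. So does $e_I$, by \eqref{eI}. In view of \eqref{mid} and \eqref{vrec} we may take $w_{n+1}=(1+Ch_n^\eps)w_n+C\varpi_n$. Hence
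\begin{equation}\label{wn}
w_n\lesssim\sum_{j\le n}\varpi_j\le\varpi .
\end{equation}

\emph{Step 3: the limit.} Let $v^n_t=v_I$ for $t\in I\in\PP_n$, taking the intervals half open except for the last one. By \eqref{vrec}--\eqref{wn},
\[
|v^{n+1}_t-v^n_t|_0\lesssim h_n^\eps+\varpi(h_n^\eps)\lesssim h_n^{\eps\kappa}.
\]
So $v^n$ converges uniformly, at this rate, to a bounded Borel map $v$.

For $I=[s,t]\in\PP_n$ we have $|u_t-u_s|_0\le|u_t\circ\mu_{s,t}-u_t|_0+h_n|v_I|_0\lesssim h_n^\alpha$. By chaining, $|u_t-u_s|_0\lesssim h^\alpha$ for all dyadic $s<t$. The maps $u_t-\id$ are bounded in $\Cb^{2+\kappa}$, so interpolation gives $|u_t-u_s|_2\lesssim h^\theta$. Extending $u$ by continuity, we obtain (a) and (b). Each $u_t$ is a diffeomorphism because $|Du_t-I|_0\le\frac12$.

\emph{Step 4: proof of (c).} By Lemma \ref{lem.smooth} it suffices to estimate $R_{s,t}=u_t\circ\mu_{s,t}-u_s-\int_s^tv$. For $[s,t]\in\PP_n$ and $n\ge n_0$ we have $R_{s,t}=\int_s^t(v^n-v)=O(h^{1+\theta})$. For $n<n_0$ this bound is trivial. For any $s\le r\le t$,
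\[
R_{s,t}-R_{s,r}-R_{r,t}\circ\mu_{s,r}=u_t\circ\mu_{s,t}-u_t\circ\mu_{r,t}\circ\mu_{s,r}+\int_r^t(v_\lambda\circ\mu_{s,r}-v_\lambda)\,d\lambda,
\]
and therefore
\begin{equation}\label{sub}
|R_{s,t}|_0\le|R_{s,r}|_0+|R_{r,t}|_0+Ch^{1+\theta}.
\end{equation}
Split an interval with dyadic endpoints at a point of lowest dyadic level. Each part is a union of consecutive members of $\bigcup_n\PP_n$ with strictly monotone lengths. Remove these one at a time, longest first, using \eqref{sub}. The remaining length at least halves each time, so the errors sum to $O(h^{1+\theta})$.

For general $s<t$, apply \eqref{sub} twice with dyadic $s<s'<t'<t$. Then let $s'\downarrow s$ and $t'\uparrow t$, so that $R_{s,s'}$ and $R_{t',t}$ tend to zero.

\emph{Step 5: proof of (d).} Let $\eta>0$ or $\eta=-1$, and use the same $n_0$ for both families. The construction does not depend on $\eta$. Put
\[
d_n=\max_{D_n}|u_t-\bar u_t|_2+\max_{\PP_n}|v_I-\bar v_I|_0,\qquad L_n=\sum_{j\le n}h_j^\eta .
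\]
At level $n$ we have $|Du_t|_2+|D\phi|_2+|v_I|_1+|e_I|_1\lesssim L_n$, by \eqref{phi}, \eqref{eI} and \eqref{wn}. Lemma \ref{lem.smooth}, \eqref{comp1} and the identity
\[
\mu^{-1}-\bar\mu^{-1}=(\mu^{-1}\circ\bar\mu-\mu^{-1}\circ\mu)\circ\bar\mu^{-1}
\]
give $|\phi-\bar\phi|_2\lesssim\varrho_\eta L_nh_n^\eta$. By \eqref{comp2}, $|e_I-\bar e_I|_0\lesssim\varrho_\eta h_n^\eta+h_n^\eps d_n$. Now write $g\circ\phi-\bar g\circ\bar\phi=(g-\bar g)\circ\bar\phi+(g\circ\phi-g\circ\bar\phi)$ in \eqref{mid} and \eqref{vrec}. With \eqref{phi} and \eqref{comp1} this yields
\[
d_{n+1}\le(1+Ch_n^\eps)d_n+C\varrho_\eta L_n^2h_n^\eta,\qquad d_{n_0}\lesssim\varrho_\eta .
\]
If $\eta>0$, then $\sup_nd_n\lesssim\varrho_\eta$, as required. If $\eta=-1$, then $d_n\lesssim\varrho_{-1}h_n^{-3}$. By Step 3 the supremum in (d) is then $O(\varrho_{-1}h_n^{-3}+h_n^\theta)$, and we optimize over $n$.
\end{proof}

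\subsection{An It\^o formula and its converse}
Let $Y$ be continuous and adapted. Let $dS=\beta\,dt+\varsigma\,dB$, where $\beta,\varsigma$ are progressive and $\int_0^1(|\beta|+|\varsigma|^2)dt<\infty$ a.s. Put $a=\varsigma\varsigma^\dagger$ and
\begin{gather}
J_{s,t}=Y_t-\Phi_{s,t}(Y_s)-\delta S_{s,t},\label{J}\\
\tilde S_t=\int_0^t\big(v_r(Y_r)+\tfrac12D^2u_r(Y_r):a_r\big)dr+\int_0^tDu_r(Y_r)\,dS_r .\notag
\end{gather}

\begin{theorem}\label{thm.ito}
Fix any sequence of partitions $\pi_n$ with mesh tending to zero. Then $J$ is negligible if and only if, almost surely, $u_t(Y_t)=Y_0+\tilde S_t$ for all $t$. If this holds and $\beta,\varsigma$ are bounded, then for all $m<\infty$ and $s<t$,
\begin{equation}\label{davie}
\|J_{s,t}\|_{m,\infty}\lesssim h^{1/2+\theta},\qquad\|\E_sJ_{s,t}\|_\infty\lesssim h^{1+\theta}.
\end{equation}
\end{theorem}

\begin{proof}
Put $\Lambda_t=u_t(Y_t)-\tilde S_t$. Given $s<t$, let
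\[
w=\Phi_{s,t}(Y_s),\qquad P=Du_t(w),\qquad Q=D^2u_t(w).
\]
These are $\F_s$-measurable, and $P,P^{-1},Q$ are bounded by $2$. Since $Y_t=w+\delta S+J$, Taylor's formula gives
\[
u_t(Y_t)=u_t(w)+P(\delta S+J)+\tfrac12Q(\delta S,\delta S)+W,\qquad|W|\lesssim|J|^2+|J||\delta S|+|\delta S|^{2+\kappa}.
\]
Expanding $Q(\delta S,\delta S)$ by the classical It\^o formula, we obtain
\begin{equation}\label{key}
\delta\Lambda_{s,t}=PJ_{s,t}+A_{s,t}+W_{s,t},
\end{equation}
where
\begin{multline*}
A_{s,t}=\Big(u_t(w)-u_s(Y_s)-\int_s^tv_r(Y_r)dr\Big)\\
+\int_s^t\big(P-Du_r(Y_r)+Q\,\delta S_{s,r}\big)dS_r+\frac12\int_s^t\big(Q-D^2u_r(Y_r)\big):a_r\,dr .
\end{multline*}
By Theorem \ref{thm.nf} and the continuity of $Y$, the first bracket is $o(h)$ and the other two brackets are $o(1)$, uniformly in $s$ and almost surely. So $A$ is negligible, by Section \ref{sec.neg}. Furthermore $\sum_{\pi_n}|\delta S|^2$ is bounded in probability, and $\max_{\pi_n}(|\delta S|+|J|)\to0$ a.s. Consequently $W$ is negligible as soon as $\sum_{\pi_n}|J|^2\to0$ in probability.

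If $J$ is negligible, it follows that $\delta\Lambda$ is negligible. Its partial sums are $\Lambda_t-\Lambda_0$, so the continuous process $\Lambda$ is constant.

Conversely, let $\Lambda$ be constant, so that $J=-P^{-1}(A+W)$. Almost surely, for large $n$ the terms $|J|^2+|J||\delta S|$ can be absorbed on the left, which leaves $|J|\lesssim|A|+|\delta S|^{2+\kappa}$. Thus $\sum_{\pi_n}|J|^2\to0$ in probability. Hence $W$ is negligible, and so is $J$.

Finally let $\beta,\varsigma$ be bounded. By Theorem \ref{thm.nf}(a),(c),
\[
|Y_t-w|\le2|u_t(Y_t)-u_t(w)|\lesssim|\delta\tilde S_{s,t}|+h .
\]
For every $m$ this gives $\|J\|_{m,\infty}\lesssim h^{1/2}$, $\|\delta Y\|_{m,\infty}\lesssim h^\alpha$ and $\|W\|_{m,\infty}\lesssim h$. The H\"older bounds of Theorem \ref{thm.nf} and the Burkholder--Davis--Gundy (BDG) inequality then give $\|A\|_{m,\infty}\lesssim h^{1/2+\theta}$ and $|\E_sA|\lesssim h^{1+\theta}$. The first bound in \eqref{davie} follows from \eqref{key}. It implies $\E_s|W|\lesssim h^{1+\theta}$, and \eqref{key} gives the second.
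\end{proof}

\section{Rough stochastic differential equations}\label{sec.rsde}

Let $\Phi$ be an Euler family, for instance \eqref{euler}. Let $b,\sigma$ be progressive and jointly measurable, and let $\xi$ be $\F_0$-measurable.

\begin{definition}\label{def.sol}
A \emph{solution} of \eqref{rsde} is a continuous adapted process $Y$ with $Y_0=\xi$ and $\int_0^1(|b_r|+|\sigma_r|^2)(Y_r)dr<\infty$ a.s., for which the remainder \eqref{J} with
\[
S_t=\int_0^tb_r(Y_r)dr+\int_0^t\sigma_r(Y_r)dB_r
\]
is negligible along some sequence of partitions.
\end{definition}

By Theorem \ref{thm.ito}, the remainder is then negligible along every sequence. In particular $Y-\xi-S$ is the limit, uniformly in probability, of the compensated Riemann sums $\sum(\Phi_{s,t}-\id)(Y_s)$. This gives \eqref{rsde} its integral meaning.

\begin{remark}\label{rem.notion}
Let $\alpha>1/3$. A solution in the sense of \cite[Def.~4.2]{FHL} satisfies $\|J\|_2=o(h^{1/2})$ and $\|\E_sJ\|_2=o(h)$. Taking $J'=\E_sJ$ shows that it is a solution in our sense, so our uniqueness statements apply to it.

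Conversely, let $b,\sigma$ be bounded and let $\Phi$ be given by \eqref{euler}. Then \eqref{davie} shows that $(Y,f(Y))$ is a stochastic controlled rough path in $\mathbf D^{2\alpha}_XL_{m,\infty}$. The composition lemma \cite[Lem.~3.11]{FHL} supplies the remaining condition of their definition. So our solutions are $L_{m,\infty}$-solutions for every $m$.
\end{remark}

Theorem \ref{thm.ito} also proves \eqref{conj}: \emph{$Y$ is a solution if and only if $Z_t=u_t(Y_t)$ solves the It\^o equation}
\begin{equation}\label{sde}
dZ_t=b^u_t(Z_t)dt+\sigma^u_t(Z_t)dB_t,\qquad Z_0=\xi,
\end{equation}
where
\[
b^u_t=\big(v_t+Du_t\,b_t+\tfrac12D^2u_t:\sigma_t\sigma_t^\dagger\big)\circ u_t^{-1},\qquad\sigma^u_t=(Du_t\,\sigma_t)\circ u_t^{-1}.
\]
Note that $u_t^{-1}$ is $2$-Lipschitz and moves points by at most $\frac12$.

\subsection{Existence and uniqueness}

\begin{theorem}\label{thm.lip}
Let $\Phi$ be of type $\eta\ge0$; for \eqref{euler} it suffices that $f\in\Cb^{1/\alpha}$. Suppose that, uniformly in $(t,\omega)$, the maps $b,\sigma$ are Lipschitz on each ball and $|b_t(y)|+|\sigma_t(y)|^2\lesssim1+|y|$. Then \eqref{rsde} has a unique solution.
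\end{theorem}

\begin{proof}
The coefficients of \eqref{sde} grow at most linearly. On each ball, $\sigma^u$ is Lipschitz and $b^u$ has modulus $Cx\log(e+1/x)$, by \eqref{mod}. We recall the classical argument for such equations. Linear growth excludes explosion, so by cutting off and stopping we may assume that the coefficients are bounded and the moduli global.

Mollify $b^u$ in space to obtain Lipschitz drifts within $c_k\to0$ of $b^u$, and let $Z^k$ be the corresponding solutions. The function $\psi(x)=x\log(e+1/x)$ is concave and increasing. It\^o's formula, BDG and Jensen's inequality show that $g(t)=\E\sup_{r\le t}|Z^k_r-Z^l_r|^2$ satisfies
\[
g(t)\lesssim c_k^2+c_l^2+\int_0^t\psi(g(r))\,dr .
\]
Since $\int_{0+}dx/\psi(x)=\infty$, Bihari's lemma shows that $(Z^k)$ is Cauchy. Its limit solves \eqref{sde}. The same inequality with $c_k=c_l=0$ gives uniqueness.
\end{proof}

\begin{corollary}\label{cor.tail}
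For any Euler family and bounded $b,\sigma$, there are $c,C>0$ such that every solution satisfies $\E_0\exp(c\sup_t|Y_t-\xi|^2)\le C$.
\end{corollary}

\begin{proof}
We have $|Y_t-Z_t|\le\frac12$, and $b^u,\sigma^u$ are bounded. Apply the exponential martingale inequality to \eqref{sde}.
\end{proof}

For comparison, \cite[Cor.~4.8]{FHL} yields the tail bound $\exp(-cR^{1/(1-\alpha)})$.

\subsection{Uniqueness below criticality}

\begin{theorem}\label{thm.ell}
Let $\Phi$ be any Euler family; for \eqref{euler} it suffices that $f\in\Cb^\gamma$ with $\gamma>1/\alpha-1$. Let $b,\sigma$ be deterministic, bounded and Borel. Assume that $\sup_t|\sigma_t|_1<\infty$ and $\sigma\sigma^\dagger\ge cI$ for some $c>0$. Then \eqref{rsde} has a unique solution on every stochastic basis, and it is adapted to the completed filtration of $(\xi,B)$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm.nf}, $b^u$ is bounded and Borel, $\sigma^u$ is bounded and Lipschitz in space, and $\sigma^u(\sigma^u)^\dagger\ge\frac c4I$. We use Veretennikov's theorem \cite{Ver}, in the following form contained in \cite[Thm.~1.1]{XXZZ}. An It\^o equation with bounded Borel drift has a pathwise unique strong solution from each starting point, provided that its diffusion matrix is square, Borel, bounded, boundedly invertible and uniformly Lipschitz in space.

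To obtain a square matrix, adjoin an independent $d$-dimensional Brownian motion $B'$ and the component $dV=dB+(\sigma^u_t)^\dagger(Z)dB'$. The pair $(Z,V)$ has diffusion matrix
\[
\begin{pmatrix}\sigma^u&0\\ I&(\sigma^u)^\dagger\end{pmatrix},
\]
which is boundedly invertible because $\sigma^u(\sigma^u)^\dagger$ is. Weak existence and pathwise uniqueness pass from $(Z,V)$ to $Z$. The Yamada--Watanabe theorem now gives the assertion for \eqref{sde}, with any initial value. It transfers to $Y_t=u_t^{-1}(Z_t)$ because $u$ is deterministic.
\end{proof}

\begin{remark}\label{rem.sharp}
Ellipticity cannot be dropped. For $2<\gamma<1/\alpha<3$, Davie \cite[Example 2]{Dav} constructs an equation $dy=g(y)d\X$ with $g\in\mathcal C^\gamma$ that has two solutions. Nor can $f$ be allowed to be progressive. Take $b=0$, $\sigma=I$ and $f_t=g(\cdot-B_t)$, with the step $\Phi_{s,t}$ formed from $f_s$. Each of Davie's solutions gives a solution $Y=y+B$, with the same remainder.
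\end{remark}

\subsection{Continuous dependence on data}

\begin{theorem}\label{thm.stab}
Let $Y,\bar Y$ be solutions for the data $(\xi,b,\sigma,\Phi)$ and $(\bar\xi,\bar b,\bar\sigma,\bar\Phi)$. For $m\in[2,\infty)$ put
\[
\vartheta=\sup_t\big\||b_t-\bar b_t|_0+|\sigma_t-\bar\sigma_t|_0\big\|_m .
\]
Then
\[
\Big\|\sup_t|\delta Y_{0,t}-\delta\bar Y_{0,t}|\Big\|_m\lesssim\big\||\xi-\bar\xi|\wedge1\big\|_m+\vartheta+\varrho
\]
in each of the following cases.
\begin{enumerate}
\item[(i)] Both families are of type $\eta>0$, the coefficients are uniformly bounded and Lipschitz, and $\varrho=\varrho_\eta$.
\item[(ii)] Both sets of data satisfy the hypotheses of Theorem \ref{thm.ell}, $\sup_t|b_t|_\nu<\infty$ for some $\nu>0$, and $\varrho=\varrho_{-1}^\theta$.
\end{enumerate}
\end{theorem}

\begin{proof}
On the event $\{|\xi-\bar\xi|>1\}\in\F_0$ use Corollary \ref{cor.tail}. We may therefore assume that $|\xi-\bar\xi|\le1$.

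The maps $b^u,\sigma^u$ are Lipschitz in case (i) and H\"older in case (ii). Also $|u_t^{-1}-\bar u_t^{-1}|_0\le2|u_t-\bar u_t|_0$. So Theorem \ref{thm.nf}(d) gives
\[
|Y_t-\bar Y_t|\lesssim|Z_t-\bar Z_t|+\varrho,\qquad
\Delta:=\sup_t\big\||b^u_t-\bar b^{\bar u}_t|_0+|\sigma^u_t-\bar\sigma^{\bar u}_t|_0\big\|_m\lesssim\vartheta+\varrho .
\]
It remains to show that $\|\sup_t|Z_t-\bar Z_t|\|_m\lesssim\|\xi-\bar\xi\|_m+\Delta$. In case (i) this follows from BDG and Gronwall's lemma.

In case (ii), the generator $\mathcal L_t$ of \eqref{sde} is uniformly elliptic, and its coefficients are bounded, measurable in time and uniformly H\"older in space. By Schauder theory for such operators \cite{KP}, the problem
\[
\partial_tU+\mathcal L_tU=-b^u\ \text{ on }[t_0,t_1],\qquad U_{t_1}=0,
\]
has a solution, in the integrated sense in time, with $\sup_t|U_t|_{2+\theta}\lesssim1$. The equation gives $|U_t|_0\lesssim t_1-t_0$. By interpolation, $|DU_t|_0\le\frac12$ if $t_1-t_0$ is below a fixed constant.

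Let $\Psi=\id+U$, which is bi-Lipschitz. By It\^o's formula, $\Psi_t(Z_t)$ has no drift and has diffusion coefficient $(D\Psi_t\sigma^u_t)(Z_t)$. Likewise $\Psi_t(\bar Z_t)$ has drift $O(\Delta)$ and diffusion coefficient $(D\Psi_t\sigma^u_t)(\bar Z_t)+O(\Delta)$. Since $D\Psi_t\sigma^u_t$ is Lipschitz, BDG and Gronwall's lemma give the estimate on $[t_0,t_1]$. Finitely many such intervals cover $[0,1]$.
\end{proof}

Proposition \ref{prop.euler} bounds $\varrho$ in terms of $f-\bar f$ and $\X-\bar\X$. In particular, for weakly geometric $\X$ the solution is in both cases the limit of the It\^o solutions driven by smooth paths whose lifts converge uniformly to $\X$ with bounded $\alpha$-H\"older norms.

\subsection{Weak solutions}
A weak solution is a solution on some stochastic basis, for some Brownian motion.

\begin{theorem}\label{thm.weak}
Let $\Phi$ be any Euler family, and let $b,\sigma$ be deterministic, bounded and Borel. Assume that $a=\sigma\sigma^\dagger\ge cI$ for some $c>0$, and that
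\[
\lim_{y'\to y}\sup_t|a_t(y')-a_t(y)|=0\qquad\text{for every }y .
\]
Then for every initial law, \eqref{rsde} has a weak solution. It is unique in law and strong Markov.
\end{theorem}

\begin{proof}
For a bounded Borel drift and a matrix $a$ as in the statement, the classical martingale problem is well posed and its solutions are strong Markov \cite[Thms.~7.2.1 and 6.2.2]{SV}. We check these conditions for \eqref{sde}. The drift $b^u$ is bounded and Borel. The matrix $(Du_t\,a_t\,Du_t^\dagger)\circ u_t^{-1}$ is bounded and at least $\frac c4I$. It inherits the continuity hypothesis, because that hypothesis holds uniformly on compact sets, and $u_t^{-1}$ is $2$-Lipschitz and moves points by at most $\frac12$. Finally, the deterministic bijection $Y\mapsto Z$ matches the weak solutions of \eqref{rsde} with those of \eqref{sde}.
\end{proof}

\appendix
\section{Random vector fields}\label{app}

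Formula \eqref{mid} looks into the future of $\Phi$, so for random $f$ it does not give an adapted $u$. When $\gamma>1/\alpha$ we can instead work directly with the smoothed steps. As in \cite{FHL}, we estimate solutions in $L_{m,\infty}$ and their differences in $L_m$. The summation is that of L\^e's stochastic sewing lemma \cite{Le}, and the induction over scales is Davie's.

Fix $m\in[2,\infty)$, $\gamma>1/\alpha$ and $0<\eta\le\min\{\alpha,\alpha\gamma-1\}$. Let $\Phi_{s,t}=\id+\sum_{k\le N}G^k_{s,t}$, where $G^k_{s,t}$ is strongly $\F_s$-measurable in $\Cb^{\gamma+1-k}$. Consider the conditions
\begin{equation}\label{sef}
\begin{gathered}
\big\||G^k_{s,t}|_{\gamma+i-k}\big\|_q\le Kh^{k\alpha},\qquad\big\||\E_s\partial\Phi_{s,r,t}|_i\big\|_q\le Kh^{1+\eta},\\
\big\||G^k_{r,t}-\E_sG^k_{r,t}|_j\big\|_{m,q}\le K(t-r)^{(i+1-j)\alpha}h^{1/2+\eta},\quad j=(i+2-k)^+ .
\end{gathered}
\end{equation}

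\begin{definition}
We call $\Phi$ a \emph{stochastic Euler family} if \eqref{sef} holds with $(i,q)=(1,\infty)$. The distance $\varrho$ between two such families is the least $K$ for which $G^k-\bar G^k$ and $\partial\Phi-\partial\bar\Phi$ satisfy \eqref{sef} with $(i,q)=(0,m)$.
\end{definition}

\begin{example}
(a) Let $\alpha>1/3$ and let $(f,f')$ be a stochastic controlled vector field as in \cite[Thm.~4.6]{FHL}. In the notation of Example \ref{ex.cvf}, those hypotheses give
\[
|\E_sR^f_{s,t}|_1\lesssim h^{\alpha+\beta},\qquad\big\||\delta f_{s,t}|_2+|\delta F_{s,t}|_1\big\|_{m,\infty}\lesssim h^\beta
\]
for some $\beta$ with $2\alpha+\beta>1$, and hence $\alpha+\beta>\frac12$. By \eqref{cvf}, conditions \eqref{sef} hold for small $\eta$.

(b) For any $\alpha$, let $f_t$ be adapted and uniformly bounded in $\Cb^\gamma$. Suppose that
\[
\big\||\delta f_{s,t}|_N\big\|_{m,\infty}\lesssim h^\beta,\qquad|\E_s\delta f_{s,t}|_N\lesssim h^{2\beta},\qquad 2\beta+\alpha>1 .
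\]
Let $\Phi_{s,t}$ be the step \eqref{euler} of $f_s$. By multilinearity, $|\E_s\delta(f_\tau)_{s,r}|_1\lesssim h^{2\beta}$. Together with Proposition \ref{prop.euler} for $f_s$, this gives \eqref{sef} for small $\eta$.
\end{example}

\begin{theorem}\label{thm.random}
Let $\Phi$ be a stochastic Euler family, and let $b,\sigma$ be progressive, uniformly bounded and Lipschitz. For every $\F_0$-measurable $\xi$ there is a unique continuous adapted $Y$ with $Y_0=\xi$ whose remainder, as in Definition \ref{def.sol}, satisfies
\[
\|J_{s,t}\|_{m,\infty}=o(h^{1/2}),\qquad\|\E_sJ_{s,t}\|_\infty=o(h)
\]
uniformly in $s$. The variable $\sup_t|Y_t-\xi|$ has all exponential moments. For two sets of data,
\[
\sup_t\|Y_t-\bar Y_t\|_m\lesssim\|\xi-\bar\xi\|_m+\vartheta+\varrho .
\]
\end{theorem}

In case (a) this is the $L_{m,\infty}$-solution of \cite{FHL}, by the argument of Remark \ref{rem.notion}.

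\begin{proof}
\emph{Step 1: one splitting.} Apply the mollifier estimates and \eqref{dmu} for each $\omega$. Since $|\mu-\Phi|_0\lesssim h^{1+\eta}$, we may define $J$ with $\mu$ in place of $\Phi$. For $s\le r\le t$, split $H=\mu_{r,t}-\id$ into $\hat H=\E_sH$ and $\check H=H-\hat H$. Then \eqref{sef} gives
\[
|\hat H|_3+|\check H|_3\lesssim h^\eta,\qquad|\E_s\partial\mu_{s,r,t}|_1\lesssim h^{1+\eta},\qquad\big\||\check H|_2\big\|_{m,\infty}\lesssim h^{1/2+\eta}.
\]
The differences for two families obey the same bounds in $L_m$, with one derivative less and a factor $\varrho$. With $w=\mu_{s,r}(Y_s)$ and $\zeta=Y_r-w=\delta S_{s,r}+J_{s,r}$, we have
\begin{equation}\label{dJ}
\delta J_{s,r,t}=(\E_s\partial\mu_{s,r,t})(Y_s)+\hat H(w+\zeta)-\hat H(w)+\check H(w+\zeta).
\end{equation}
For a variable attached to $[s,t]$ put $\br A=h^{-1/2}\|A|\F_s\|_m+h^{-1}|\E_sA|$. We have
\[
\hat H(w+\zeta)-\hat H(w)=D\hat H(w)\zeta+O(|\hat H|_2|\zeta|^2),\qquad|\E_s\check H(w+\zeta)|\le\E_s(|\check H|_1|\zeta|),
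\]
the latter because $\E_s\check H(w)=0$. These control the conditional mean of \eqref{dJ}. For its moment, bound the last three terms by $|\hat H|_1|\zeta|+|\check H|_0$. We find
\begin{equation}\label{one}
\br{\delta J}\lesssim h^\eta(1+\br\zeta)^2 .
\end{equation}
If $\br\zeta+\br{\bar\zeta}\lesssim1$, we claim that
\begin{equation}\label{two}
\|\br{\delta J-\delta\bar J}\|_m\lesssim h^\eta\big(\varrho+\|Y_s-\bar Y_s\|_m+\|\br{\zeta-\bar\zeta}\|_m\big).
\end{equation}
The proof of \eqref{one} is linear in $|\E_s\partial\mu|_0$, $|\hat H|_2$ and $|\check H|_1$, so changing the family contributes $\varrho h^\eta$. It remains to change the arguments. The first term of \eqref{dJ} is Lipschitz with constant $Ch^{1+\eta}$. Along the segment from $(\bar w,\bar\zeta)$ to $(w,\zeta)$, the derivative of the other terms is
\[
\big(D\hat H(w+\zeta)-D\hat H(w)\big)\dot w+D\hat H(w+\zeta)\dot\zeta+D\check H(w+\zeta)(\dot w+\dot\zeta).
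\]
Its size is $\lesssim h^\eta(|\zeta||\dot w|+|\dot\zeta|)+|\check H|_1|\dot w|$. Expanding around $w$ and using $\E_sD\check H(w)=0$, we see that its conditional mean is
\[
\lesssim h^\eta\big((|\E_s\zeta|+\E_s|\zeta|^2)|\dot w|+|\E_s\dot\zeta|+\E_s|\zeta||\dot\zeta|\big)+\E_s\big(|\check H|_2(|\zeta||\dot w|+|\dot\zeta|)\big).
\]
Since $\|\dot w\|_m\lesssim\varrho+\|Y_s-\bar Y_s\|_m$, the conditional Cauchy--Schwarz inequality gives \eqref{two}.

\emph{Step 2: a priori bounds.} Write $[A]_{k,q}=\max_{I\in\PP_k}\|\br{A_I}\|_q$, where $\delta J_I$ is taken at the midpoint of $I$. For $I\in\PP_k$ and $n\ge k$,
\[
J_I=\sum_{\PP_n\ni I'\subset I}J_{I'}+\sum_{j=k}^{n-1}\ \sum_{\PP_j\ni I'\subset I}\delta J_{I'} .
\]
Split each summand into its conditional mean and a martingale difference. The conditional BDG and Minkowski inequalities give, for $q\in\{m,\infty\}$,
\begin{equation}\label{sew}
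[J]_{k,q}\lesssim[J]_{n,q}+\sum_{j=k}^{n-1}[\delta J]_{j,q}.
\end{equation}
The same holds for $J-\bar J$.

The \emph{scheme of level $n$} is the adapted process that starts at $\xi$, is constant on $[s,t)$ and has $J_{s,t}=0$, for every $[s,t]\in\PP_n$. For a scheme $[J]_{n,\infty}=0$, and for a solution $[J]_{n,\infty}\to0$. In both cases $[\delta S]_{j,\infty}\lesssim1$. Choose $k_0$ large. By \eqref{one} and \eqref{sew}, downward induction on $k$ preserves the bound $[J]_{k,\infty}\le1$ down to $k_0$, and yields
\begin{equation}\label{apri}
[J]_{k,\infty}\lesssim h_k^\eta .
\end{equation}
This holds for $k_0\le k\le n$ for a scheme, and for all $k\ge k_0$ for a solution. On the same intervals $\|\delta Y\|_{m,\infty}\lesssim h^\alpha$.

\emph{Step 3: comparison.} Let each of $Y,\bar Y$ be a solution or a scheme of level at least $n$, with $\xi-\bar\xi\in L_m$. Restrict time to $[0,h_{k_0}]$ and put
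\[
\Gamma=\sup_t\|Y_t-\bar Y_t\|_m+\vartheta+\varrho+h_n^\eta<\infty .
\]
Then $[\delta S-\delta\bar S]_{k,m}\lesssim\Gamma$. By \eqref{two}--\eqref{apri},
\[
[J-\bar J]_{k,m}\lesssim h_n^\eta+\sum_{j=k}^{n-1}h_j^\eta\big(\Gamma+[J-\bar J]_{j+1,m}\big).
\]
For large $k_0$ we deduce $[J-\bar J]_{k,m}\lesssim\Gamma$. So the increments of $Y-\bar Y$ over $\PP_k$ are $O(h_k^\eta\Gamma)$ in $L_m$, for $k_0\le k\le n$. Sum along the binary expansion of $t$, using Step 2 beyond level $n$. This gives
\[
\sup_t\|Y_t-\bar Y_t\|_m\le\|\xi-\bar\xi\|_m+Ch_{k_0}^\eta\Gamma+Ch_n^\eta,
\]
with $C$ independent of $k_0$. Fix $k_0$ with $Ch_{k_0}^\eta\le\frac12$, absorb, and repeat on each interval of $\PP_{k_0}$. On $[0,1]$ we obtain
\[
\sup_t\|Y_t-\bar Y_t\|_m\lesssim\|\xi-\bar\xi\|_m+\vartheta+\varrho+h_n^\eta .
\]
This proves uniqueness and stability. It also shows that the schemes, minus $\xi$, converge in $L_m$ uniformly in $t$.

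\emph{Step 4: existence.} The It\^o parts of the schemes converge to a continuous process $S$, and the limit $Y$ inherits \eqref{apri} by Fatou's lemma. Thus $\|\max_{\PP_k}|J|\|_2\lesssim h_k^\eta$. As $|\mu-\id|_0\lesssim h^\alpha$, the process $Y-S$ is a.s.\ uniformly continuous on the dyadic points. So $Y$ has a continuous version, $S$ is its It\^o part, and $\|\delta Y\|_{m,\infty}\lesssim h^\alpha$ by chaining. The John--Nirenberg inequality \cite[Prop.~2.8]{FHL} says that this last bound gives all exponential moments.

It remains to extend \eqref{apri} to all short intervals. For endpoints in a fixed $D_n$, argue by induction on the length, assuming that $\br J\le1$ on shorter intervals. Decompose $[s,t]$ as in Step 4 of Theorem \ref{thm.nf}. Every $\zeta$ that occurs has $\br\zeta\lesssim1$. So \eqref{one} and \eqref{apri} sum geometrically to $\br{J_{s,t}}\le Ch^\eta$, which is at most $1$ for small $h$. General endpoints are reached by two more applications of \eqref{one}, as in that step, because $J$ and $\delta S$ tend to zero in $L_{m,\infty}$ on shrinking intervals.
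\end{proof}

\end{document}
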